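\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in,centering]{geometry}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\Z}{\mathbb Z}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Ex}[Thm]{Example}

\title[Auslander-Reiten components of infinite Dynkin type]
{Almost all Auslander-Reiten components \\ are of infinite Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an arbitrary finite-dimensional algebra over an algebraically closed field. We prove that all but finitely many components of the Auslander-Reiten quiver of $A$ are stable tubes or of the form $\Z A_\infty$, $\Z A_\infty^\infty$ or $\Z D_\infty$. This answers a question of Ringel. We also prove that if $\Z\Delta$ is a non-periodic stable component, then $\Delta$ consists of a finite part and finitely many rays. Thus the infinite quivers used by Crawley-Boevey and Ringel to construct large regular components are the only possible ones. In particular, only finitely many $\tau$-orbits carry almost split sequences with four or more middle terms. The proof studies cokernels of irreducible maps and of their composites, and moves the resulting inequalities along $\tau$-orbits by Auslander-Reiten duality.
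\end{abstract}
\maketitle

\section{\bf Introduction}

\subsection{} By D. Happel, U. Preiser and C. M. Ringel [HPR] and Y. Zhang [Z], a regular component of an Auslander-Reiten quiver is a stable tube or has the form $\Z\Delta$, for a valued quiver $\Delta$ without oriented cycles. These theorems say little about which $\Delta$ occur, or how often.

For several classes of algebras the answer is known. Over a wild hereditary algebra all regular components are $\Z A_\infty$ ([R1]). For group algebras the tree classes were determined by P. Webb [W] and K. Erdmann [E2], and Webb's theorem extends to self-injective algebras under finiteness conditions on cohomology and on the Nakayama functor ([EHSST]). Over a tame algebra almost all indecomposable modules of each dimension lie in homogeneous tubes ([CB1]).

On the other hand, wild quivers $\Delta$ do occur. Finite ones arise from tilted algebras ([R3]). W. Crawley-Boevey and Ringel [CR] constructed regular components $\Z\Delta$ for the infinite quivers $\Delta$ which become a disjoint union of quivers of type $A_\infty$ when finitely many vertices are deleted. This leaves two questions (see the problems in [R2] and the survey [L]).

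\vskip5pt

(a) \ Are all but finitely many components of a given algebra stable tubes or of infinite Dynkin type?

(b) \ Can $\Delta$ be more complicated than in [CR]? For instance, can it have infinitely many branch vertices?

\vskip5pt

The closest general result known to us is A. Skowro\'nski's theorem that all but finitely many {\it generalized standard} components are stable tubes ([S]). The aim of this paper is to answer (a) and (b) with no hypothesis on the algebra or on the components.

\subsection{} Throughout, $k$ is an algebraically closed field, $A$ is a finite-dimensional $k$-algebra, and modules are finite-dimensional left $A$-modules. We write $\Gamma_A$ for the Auslander-Reiten quiver and $\tau$ for the translation. An indecomposable module $X$ is {\it stable} if $\tau^nX\ne0$ for all $n\in\Z$. A {\it stable component} is a connected component of the full subquiver of $\Gamma_A$ formed by the stable modules. A component of $\Gamma_A$ is {\it regular} if all its modules are stable.

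\begin{Thm}\label{main} All but finitely many connected components of $\Gamma_A$ have one of the forms
$$\Z A_\infty/\langle\tau^n\rangle\ \ (n\ge1),\qquad \Z A_\infty,\qquad \Z A_\infty^\infty,\qquad \Z D_\infty.$$
\end{Thm}

\begin{Thm}\label{shape} Let $\Z\Delta$ be a stable component of $\Gamma_A$ without $\tau$-periodic modules. Then $\Delta$ has a finite set of vertices whose complement is a disjoint union of finitely many $($possibly zero$)$ quivers of type $A_\infty$.
\end{Thm}

{\bf Remark.} $(1)$ \ None of the four forms can be omitted from Theorem \ref{main}; see Section 8. If $A$ is representation-infinite, then $\Gamma_A$ has infinitely many components, by a recent result of W. Chang and Q. Tang [CT]. So infinitely many of them have the listed forms.

$(2)$ \ Theorem \ref{shape} is a converse to the construction in [CR].

$(3)$ \ Our argument gives no explicit bound for the number of exceptional components.

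\subsection{} For an indecomposable non-projective module $X$, let $\alpha(X)$ be the number of indecomposable summands in the middle term of the almost split sequence ending at $X$. We call these summands the {\it middle terms}.

\begin{Cor}\label{middle} $(1)$ \ Outside finitely many $\tau$-orbits, every indecomposable module $X$ is stable, and either $\alpha(X)\le2$, or $\alpha(X)=3$ and $X$ lies in a component $\Z D_\infty$.

\vskip5pt

$(2)$ \ Let $A$ be Gorenstein. Up to shift and $\tau$, only finitely many Auslander-Reiten triangles of $K^b(A\mbox{-}{\rm proj})$ have four or more middle terms.
\end{Cor}

\subsection{} All these statements will be deduced in Section 7 from one finiteness theorem. A {\it wild pattern} is, roughly, an immersed copy of $\Z H$ in the stable part of $\Gamma_A$, where $H$ is a minimal wild tree; see Definition \ref{pattern}.

\begin{Thm}\label{finite} Only finitely many $\tau$-orbits of $\Gamma_A$ meet a wild pattern.
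\end{Thm}

One step of the method resembles the way P. Guo and P. Zhang show that objects of exceptional cycles lie at the mouth ([GZ, Theorem 1.1, Lemmas 3.3 and 3.4]). They divide the middle term of an Auslander-Reiten triangle into two parts. This gives a square whose opposite sides have the same cone, and Serre duality turns information about the cones into a bound on the number of middle terms.

A similar square appears here for large modules instead of exceptional objects. If an irreducible monomorphism has a large cokernel, then small modules cannot distinguish the resulting exact sequence from a split one. By Auslander-Reiten duality, the inequality between the dimensions of its two ends then persists along a long stretch of the $\tau$-orbit (Section 3). In a limit of infinitely many wild patterns (Section 4) it persists forever, and this conflicts with the growth of dimensions in both directions (Section 6). Patterns of bounded dimension need a separate argument (Section 5).

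The pullback argument in Lemma \ref{gap} extends the characterization of irreducible maps by M. Auslander and I. Reiten [AR]; kernels of such maps are studied in [K1] and [Br]. Section 5 uses Crawley-Boevey's characters [CB2]. The invariant constructed there is suggested by the action of $\tau$ on generic modules ([K2]), and is used in the manner of [HPR] and [W].

\section{\bf Preliminaries}

\subsection{Radical powers} Our general reference is [ARS]. Put $[X,Y]=\dim\Hom_A(X,Y)$, and let $\rad$ be the radical of the module category. If $X,Y$ are indecomposable and $\rad^e(X,Y)\ne\rad^{e+1}(X,Y)$, then $\Gamma_A$ has a path of length $e$ from $X$ to $Y$.

A path $X_0\to\cdots\to X_d$ is {\it sectional} if $X_{j-1}\not\cong\tau X_{j+1}$ for $0<j<d$. A composite of irreducible maps along such a path does not lie in $\rad^{d+1}$ ([IT]).

\begin{Lem}\label{deep} Let $X$ be indecomposable and $d\ge1$. If no path of length less than $d$ leads from $X$ to an injective module, then $\rad^d(X,Y)\ne\rad^{d+1}(X,Y)$ for some indecomposable $Y$.
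\end{Lem}

\begin{proof} A non-zero map from $X$ to an indecomposable injective module must lie in $\rad^d$, so $\rad^d(X,-)\neq0$. By iterating left almost split maps, this functor is generated by a single map $g:X\to E$. If $g\in\rad^{d+1}$, then $g=rg$ with $r\in\rad(E,E)$. Since $r$ is nilpotent, this gives $g=0$, a contradiction.
\end{proof}

\subsection{Neighbours} Put $c=1+(\dim A)^2$. Since $\dim\tau^{\pm1}X\le(\dim A)^2\dim X$, any two adjacent vertices $X,Y$ of $\Gamma_A$ satisfy
\begin{equation}\label{ratio}\dim Y\le c\,\dim X,\end{equation}
and an almost split sequence has at most $c^2$ middle terms. Distances are measured in the underlying graph of $\Gamma_A$, which is locally finite.

\begin{Lem}\label{far} For each $R\ge0$, only finitely many $\tau$-orbits contain a module at distance at most $R$ from a non-stable module.
\end{Lem}

\begin{proof} A non-stable orbit contains a projective or an injective module, so there are finitely many of them. By induction on $R$, it suffices to show that any orbit $O$ is adjacent to only finitely many stable orbits. If $Y\in O$ is adjacent to a stable module $Y'$, then $\tau^{\pm1}Y$, when non-zero, is adjacent to $\tau^{\pm1}Y'$. So a fixed module of $O$ has a neighbour in every stable orbit adjacent to $O$.
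\end{proof}

\subsection{Trees and patterns} As $k$ is algebraically closed, all valuations are symmetric. A {\it tree} $T$ will mean a locally finite tree whose edges carry positive integers $a_{vw}=a_{wv}$; we put $a_{vw}=0$ for non-adjacent vertices. Neighbours of $v$ are counted with these multiplicities, and their number is the {\it valence} of $v$. Subtrees keep the multiplicities.

Colour the vertices alternately by $\varepsilon(v)\in\{0,1\}$. The translation quiver $\Z T$ has vertices $(v,t)$ with $t\equiv\varepsilon(v)$ mod $2$, arrows $(v,t)\to(w,t+1)$ of valuation $a_{vw}$, and $\tau(v,t)=(v,t-2)$. Up to isomorphism this is the usual $\Z T$, for any orientation of $T$.

A finite tree is {\it wild} if it is neither Dynkin nor Euclidean. Equivalently, the matrix $(a_{vw})$ has a positive eigenvector with eigenvalue $\lambda>2$. A wild tree with no proper wild subtree is {\it hyperbolic}. Hyperbolic trees have at most $10$ vertices ([Ka, Chapter 4]). An infinite tree with no hyperbolic subtree is $A_\infty$, $A_\infty^\infty$ or $D_\infty$ ([HPR]).

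\begin{Def}\label{pattern} Let $\Gamma$ be a stable valued translation quiver. A wild pattern of shape $H$ in $\Gamma$, where $H$ is a hyperbolic tree, is a map $p$ from the vertices of $\Z H$ to those of $\Gamma$ with the following properties. It commutes with $\tau$; and for each $(v,t)$, the family of the $p(w,t+1)$, each repeated $a_{vw}$ times, is a subfamily of the middle terms of the mesh starting at $p(v,t)$.

A wild pattern of $\Gamma_A$ is one in a stable component.
\end{Def}

A function $f$ on $\Gamma$ is {\it additive} if $f(Y)+f(\tau^{-1}Y)$ is always the sum of the values of $f$ on the middle terms of the mesh starting at $Y$. Let $f$ be positive and additive, let $p$ be a wild pattern, and let $(y_v)$ be a positive eigenvector of $H$ with eigenvalue $\lambda>2$. Summing over the meshes gives
\begin{equation}\label{convex}
u_{t-1}+u_{t+1}\ge\lambda u_t,\qquad\mbox{where}\quad u_t=\sum_{\varepsilon(v)\equiv t}y_v\,f(p(v,t)).
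\end{equation}

\subsection{Structure theorems} We use the following known results.

\vskip5pt

(S1) \ ([Rm], [HPR]) A connected stable valued translation quiver without loops is isomorphic to $\Z T/G$, where $T$ is a tree and $G$ is an admissible group of automorphisms. The group $G$ acts freely on vertices, and the projection maps meshes isomorphically onto meshes.

(S2) \ ([HPR], [Z]) A stable component of $\Gamma_A$ containing a $\tau$-periodic module is finite or a stable tube. Any other stable component is $\Z\Delta$, for a connected valued quiver $\Delta$ without oriented cycles.

(S3) \ (Auslander; see [ARS, VI.1]) A component of $\Gamma_A$ whose modules have bounded dimension is finite and contains a projective module.

\section{\bf Transport of inequalities along $\tau$-orbits}

\subsection{} We apply $\tau$ and $\tau^{-1}$ to arbitrary modules, summand by summand. Let $\mathcal H$ be the group of integer-valued functions on modules generated by the functions $[W,-]$.

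\begin{Lem}\label{span} For every $m\in\Z$, the function $Z\mapsto\dim\tau^mZ$ belongs to $\mathcal H$.
\end{Lem}

\begin{proof} Let $P_1\to P_0\to Z\to0$ be a minimal projective presentation. Auslander-Reiten duality gives ([ARS, IV.4])
\begin{equation}\label{ar}[W,\tau Z]=[Z,W]-[P_0,W]+[P_1,W]\end{equation}
for all $W$. Moreover $[P,-]=[-,\nu P]$ for projective $P$, where $\nu$ is the Nakayama functor. Every module is the direct sum of an injective module and a module $\tau Z$. So, reading (\ref{ar}) as an identity in $W$, we see that $\mathcal H$ is also generated by the functions $[-,W]$. In particular, the definition of $\mathcal H$ is self-dual.

Now fix $W$ and let $Z$ vary. Let $S$ be a simple module with injective envelope $I$. The projective cover of $S$ occurs $[Z,S]$ times in $P_0$, and
$$\dim\Ext^1_A(Z,S)=[Z,I/S]-[Z,I]+[Z,S]$$
times in $P_1$. Hence (\ref{ar}) shows that $Z\mapsto[W,\tau Z]$ lies in $\mathcal H$. So $\mathcal H$ is closed under composition with $\tau$, and dually with $\tau^{-1}$. It contains $\dim=[A,-]$.
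\end{proof}

For each $m$, fix an expression of $\dim\tau^m(-)$ as a combination of functions $[W,-]$. Let $b_m$ be the largest dimension of a module $W$ which occurs in it.

\subsection{} We say that a map $u:X\to Y$ {\it has gap $b$}, where $b\ge0$, if in every factorization $X\to E\to Y$ of $u$ with $\dim E\le\dim X+b$, the map $X\to E$ is a split monomorphism.

\begin{Lem}\label{gap} If $u:X\to Y$ has gap $b_m$, then $\dim\tau^mY\ge\dim\tau^mX$.
\end{Lem}

\begin{proof} Taking $E={\rm Im}\,u$ shows that $u$ is injective. Let $Z$ be its cokernel. Let $W\to Z$ be any map with $\dim W\le b_m$, and form the pullback $0\to X\to E\to W\to0$ of the sequence $0\to X\to Y\to Z\to0$. Then $u$ factors through $X\to E$, and $\dim E\le\dim X+b_m$. So the pullback splits, that is, $W\to Z$ lifts to $Y$.

Therefore $[W,Y]=[W,X]+[W,Z]$ whenever $\dim W\le b_m$. By the choice of $b_m$,
$$\dim\tau^mY=\dim\tau^mX+\dim\tau^mZ.\qedhere$$
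\end{proof}

\begin{Lem}\label{sources} A map $u:X\to Y$ has gap $b$ in each of the following cases.

\vskip5pt

$(1)$ \ The map $u$ is irreducible, and $\dim Y>\dim X+b$.

\vskip5pt

$(2)$ \ The modules $X,Y$ are indecomposable, $u\notin\rad^{d+1}(X,Y)$, and on every path of length at most $d$ from $X$ to $Y$, all vertices after the initial one have dimension greater than $\dim X+b$.
\end{Lem}

\begin{proof} Let $X\to E\to Y$ be a factorization of $u$ with $\dim E\le\dim X+b$.

$(1)$ \ The map $E\to Y$ is not surjective, so $X\to E$ is a split monomorphism.

$(2)$ \ There is an indecomposable summand $E'$ of $E$ such that the components $f:X\to E'$ and $g:E'\to Y$ satisfy $gf\notin\rad^{d+1}$. Thus $f\in\rad^e\setminus\rad^{e+1}$ and $g\in\rad^{e'}\setminus\rad^{e'+1}$ with $e+e'\le d$. So there is a path of length $e+e'$ from $X$ to $Y$ which reaches $E'$ after $e$ steps. Since $\dim E'\le\dim X+b$, the hypothesis forces $e=0$. Then $f$ is an isomorphism, and $X\to E$ is a split monomorphism.
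\end{proof}

\section{\bf The limit quiver}

In Sections 4--6 we assume that Theorem \ref{finite} fails for $A$.

\subsection{} Choose infinitely many distinct $\tau$-orbits which meet wild patterns, and in the $i$-th orbit choose a module $X_i$ {\it of minimal dimension}. Let $p_i$ be a wild pattern through $X_i$.

The shapes of these patterns have at most $10$ vertices, and valences at most $c^2$. Pass to a subsequence and compose each $p_i$ with a power of $\tau$. We may then assume that all the $p_i$ have the same shape $H$, and that $X_i=p_i(v_0,t_0)$ for a fixed vertex $(v_0,t_0)$ of $\Z H$.

Fix a non-principal ultrafilter on the set of indices. ``Almost all $i$'' and ``$\lim$'' refer to this ultrafilter.

\subsection{} Consider sequences $Y=(Y_i)$ of indecomposable modules, and identify two sequences if their terms are isomorphic for almost all $i$. Draw an arrow $Y\to Y'$ of valuation $a$ if $\Gamma_A$ has such an arrow $Y_i\to Y_i'$ for almost all $i$. Let $\Lambda$ be the connected component of the resulting quiver which contains $X=(X_i)$.

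\begin{Lem}\label{limit} $(1)$ \ Let $Y\in\Lambda$, and let $W$ be a fixed module. For almost all $i$, the module $Y_i$ is stable and is not a direct summand of $W$.

\vskip5pt

$(2)$ \ With $\tau Y=(\tau Y_i)$, the quiver $\Lambda$ is a stable valued translation quiver without loops. If $Y^1,\dots,Y^r$ are the middle terms of the mesh starting at $Y$, then for almost all $i$ there is an almost split sequence
$$0\longrightarrow Y_i\longrightarrow Y^1_i\oplus\cdots\oplus Y^r_i\longrightarrow\tau^{-1}Y_i\longrightarrow0.$$

$(3)$ \ Let $Y\in\Lambda$. Paths of bounded length in $\Gamma_A$ starting at the $Y_i$ define a path in $\Lambda$ starting at $Y$.

\vskip5pt

$(4)$ \ The quiver $\Lambda$ has a wild pattern $p$ through $X$. In particular, some mesh of $\Lambda$ has at least three middle terms.
\end{Lem}

\begin{proof} $(1)$ \ For some $R$, the distance from $X_i$ to $Y_i$ is at most $R$ for almost all $i$. The $X_i$ lie in distinct orbits. So the claims follow from Lemma \ref{far} and the local finiteness of $\Gamma_A$.

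$(2)$ \ The number of middle terms of the almost split sequence starting at $Y_i$ is between $1$ and $c^2$. So it has the same value $r$ for almost all $i$. Numbering the middle terms gives $r$ sequences, and these are the immediate successors of $Y$ and the immediate predecessors of $\tau^{-1}Y$, with the correct multiplicities. There are no loops because $\Gamma_A$ has none.

$(3)$ \ Almost all of the paths have the same length.

$(4)$ \ Put $p(v,t)=(p_i(v,t))_i$. Since $\lambda>2$, some vertex of $H$ has valence at least $3$.
\end{proof}

\section{\bf Modules of bounded dimension}

In this section we prove

\begin{Prop}\label{bounded} One has $\lim\dim X_i=\infty$.
\end{Prop}

\subsection{} Let $\mathcal A$ be an essentially small abelian category. A {\it character} of $\mathcal A$ is a function $\chi$ from objects to non-negative integers which is additive on short exact sequences. Its zeros form a Serre subcategory $\ker\chi$. It descends to $\mathcal A/\ker\chi$, where it is positive on non-zero objects; so all objects of this quotient have finite length. Put
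$$\mu(\chi)=\sum_S\chi(S),$$
where $S$ runs over the isomorphism classes of simple objects of $\mathcal A/\ker\chi$.

\begin{Lem}\label{mu} $(1)$ \ One has $\mu(\chi'+\chi'')=\mu(\chi')+\mu(\chi'')$.

\vskip5pt

$(2)$ \ Let $\mathcal B$ be a Serre subcategory of $\mathcal A$. If every simple object of $\mathcal A/\ker\chi$ is represented by an object of $\mathcal B$, then $\mu(\chi|_{\mathcal B})=\mu(\chi)$.
\end{Lem}

\begin{proof} $(1)$ \ Put $\chi=\chi'+\chi''$. Then $\mathcal A/\ker\chi'$ is a Serre quotient of the length category $\mathcal A/\ker\chi$. Its simple objects correspond to the simple objects $S$ of the latter with $\chi'(S)\ne0$. So $\mu(\chi')=\sum_S\chi'(S)$, summed over all simple objects of $\mathcal A/\ker\chi$. The same holds for $\chi''$.

$(2)$ \ The functor $\mathcal B/(\mathcal B\cap\ker\chi)\to\mathcal A/\ker\chi$ is exact and fully faithful, and its essential image is closed under subquotients. So it induces a bijection on simple objects.
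\end{proof}

\subsection{} Let $\mathcal F$ be the abelian category of finitely presented covariant $k$-linear functors from modules to vector spaces. Each $F\in\mathcal F$ has a resolution of length at most two by functors $\Hom_A(W,-)$. Hence the function $\dim F(-)$ lies in $\mathcal H$.

For an indecomposable module $W$, the simple functor $S_W=\Hom_A(W,-)/\rad(W,-)$ lies in $\mathcal F$. It is a subquotient in $\mathcal F$ of every $F$ with $F(W)\ne0$.

Let $\mathcal F_{\rm p}$ and $\mathcal F_{\rm i}$ be the Serre subcategories of functors which vanish on the projective modules and on the injective modules, respectively. They are the categories of finitely presented functors on the projectively and the injectively stable module categories. Since $\tau$ is an equivalence between these stable categories, we have an equivalence
\begin{equation}\label{equiv}\mathcal F_{\rm i}\longrightarrow\mathcal F_{\rm p},\qquad F\mapsto F\circ\tau.\end{equation}

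\subsection{Proof of Proposition \ref{bounded}} Suppose that $\lim\dim X_i<\infty$. By (\ref{ratio}), $\lim\dim Y_i<\infty$ for every $Y\in\Lambda$. So
$$\chi_Y(F)=\lim\dim F(Y_i)$$
defines a character of $\mathcal F$. Put $\mu(Y)=\mu(\chi_Y)$.

\vskip5pt

{\bf Step 1.} \ One has $0<\mu(Y)<\infty$.

Every $F\in\mathcal F$ is a subquotient of a finite power of the forgetful functor $U=\Hom_A(A,-)$. So the simple objects of $\mathcal F/\ker\chi_Y$ are the composition factors of $U$. Also $\chi_Y(U)=\lim\dim Y_i>0$.

\vskip5pt

{\bf Step 2.} \ The function $\mu$ is additive on $\Lambda$.

The functor $\Hom_A(W,-)$ is exact on an almost split sequence unless the last term is a summand of $W$. Since $\dim F(-)\in\mathcal H$, Lemma \ref{limit}$(1)$ and $(2)$ give
$$\chi_Y+\chi_{\tau^{-1}Y}=\chi_{Y^1}+\cdots+\chi_{Y^r}.$$
Now apply Lemma \ref{mu}$(1)$.

\vskip5pt

{\bf Step 3.} \ One has $\mu(\tau Y)=\mu(Y)$.

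Define a character by $\chi(F)=\chi_Y(F)+\dim F(A)$. As in the proof of Lemma \ref{mu}$(1)$, every simple object of $\mathcal F/\ker\chi_Y$ is represented by a functor $F$ which is simple in $\mathcal F/\ker\chi$ and has $\chi_Y(F)\ne0$.

Suppose that $F(P)\ne0$ for an indecomposable projective module $P$. Then $S_P$ is a subquotient of $F$ with $\chi(S_P)\ne0$, so $F\cong S_P$ in $\mathcal F/\ker\chi$. This gives $\chi_Y(F)=\chi_Y(S_P)=0$, because $Y_i\not\cong P$ for almost all $i$. This contradiction shows that $F\in\mathcal F_{\rm p}$.

By Lemma \ref{mu}$(2)$ we get $\mu(Y)=\mu(\chi_Y|_{\mathcal F_{\rm p}})$. The same argument with an injective cogenerator in place of $A$ gives $\mu(\tau Y)=\mu(\chi_{\tau Y}|_{\mathcal F_{\rm i}})$. These numbers are equal, since (\ref{equiv}) is an equivalence and $\chi_{\tau Y}(F)=\chi_Y(F\circ\tau)$ for $F\in\mathcal F_{\rm i}$.

\vskip5pt

{\bf Step 4.} \ Apply (\ref{convex}) to $f=\mu$ and the pattern $p$. By Step 3 the sequence $(u_t)$ has period $2$. Hence $2u_0\ge\lambda u_1$ and $2u_1\ge\lambda u_0$. This is impossible, as $\lambda>2$ and $u_0,u_1>0$. \hfill$\square$

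\section{\bf Proof of Theorem \ref{finite}}

\subsection{The normalized dimension} For $Y\in\Lambda$ put
$$\ell(Y)=\lim\frac{\dim Y_i}{\dim X_i}.$$
By (\ref{ratio}) this is a positive real number, and by Lemma \ref{limit}$(2)$ the function $\ell$ is additive.

\begin{Lem}\label{growth} For every $Y\in\Lambda$, the value $\ell(\tau^nY)$ tends to $\infty$ both as $n\to+\infty$ and as $n\to-\infty$.
\end{Lem}

\begin{proof} If $Y$ has distance $R$ from $X$, then $c^{-R}\le\ell(\tau^nY)/\ell(\tau^nX)\le c^R$ for all $n$. By the minimality of $\dim X_i$ in its orbit, $\ell(\tau^nX)\ge1$. So the sequence $(u_t)$ of (\ref{convex}), formed with $f=\ell$ and the pattern $p$, has a positive lower bound $\delta$. Then
$$u_{t-1}-2u_t+u_{t+1}\ge(\lambda-2)\delta>0$$
for all $t$, so $u_t\to\infty$ as $t\to\pm\infty$. The first inequalities transfer this to the orbit of $X$, and then to every orbit.
\end{proof}

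\begin{Lem}\label{persist} Let $Y\in\Lambda$.

\vskip5pt

$(1)$ \ Let $Y^1,\dots,Y^s$ be a subfamily of the middle terms of the mesh starting at $Y$. If $\sum_j\ell(Y^j)>\ell(Y)$, then $\sum_j\ell(\tau^mY^j)\ge\ell(\tau^mY)$ for all $m\in\Z$.

\vskip5pt

$(2)$ \ Let $Y'\in\Lambda$, and suppose that $\Hom_A(Y_i,Y_i')\ne\rad^{d+1}(Y_i,Y_i')$ for almost all $i$. Suppose also that on every path of length at most $d$ from $Y$ to $Y'$, each vertex $E$ after the initial one satisfies $\ell(E)>\ell(Y)$. Then $\ell(\tau^mY')\ge\ell(\tau^mY)$ for all $m\in\Z$.
\end{Lem}

\begin{proof} Fix $m$. By Proposition \ref{bounded}, we have $b_m/\dim X_i\to0$.

In $(1)$, the irreducible maps $Y_i\to\bigoplus_jY_i^j$ therefore satisfy the hypothesis of Lemma \ref{sources}$(1)$ with $b=b_m$, for almost all $i$.

In $(2)$, choose maps $Y_i\to Y_i'$ outside $\rad^{d+1}$. They satisfy the hypothesis of Lemma \ref{sources}$(2)$ with $b=b_m$, for almost all $i$. Indeed, otherwise Lemma \ref{limit}$(3)$ would give a path of length at most $d$ from $Y$ to $Y'$ with a non-initial vertex $E$ such that $\ell(E)\le\ell(Y)$.

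In both cases apply Lemma \ref{gap}, divide by $\dim X_i$, and pass to the limit.
\end{proof}

\subsection{The shape of $\Lambda$} Write $\Lambda=\Z T/G$ as in (S1), and regard $\ell$ as a $G$-invariant additive function $\ell(v,t)$ on $\Z T$. In what follows, $t$ and $s$ always have the parity required by the vertex in question.

\begin{Prop}\label{star} The tree $T$ consists of a vertex $o$ and three finite or infinite arms, with all multiplicities equal to $1$. Along each arm $o=x_0,x_1,x_2,\dots$ one has
\begin{equation}\label{down}\ell(x_{a+1},t\pm1)\le\ell(x_a,t).\end{equation}
Moreover $G=1$, so that $\Lambda=\Z T$.
\end{Prop}

\begin{proof} Let $x$ be a vertex of $T$. Let $J$ be a subfamily of its neighbours, let $J'$ be the complementary subfamily, and put $\ell(J,t)=\sum_{w\in J}\ell(w,t)$. The division of the middle terms into $J$ and $J'$ gives a square, and the differences along opposite sides are equal:
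\begin{align*}
\ell(J,t+1)-\ell(x,t)&=\ell(x,t+2)-\ell(J',t+1)=:\beta(t),\\
\ell(J',t+1)-\ell(x,t)&=\ell(x,t+2)-\ell(J,t+1)=:\gamma(t).
\end{align*}
By Lemma \ref{persist}$(1)$, if $\beta$ is positive somewhere, then it is non-negative everywhere. So $\beta\ge0$ everywhere or $\beta\le0$ everywhere. The same is true of $\gamma$.

On the other hand, $\beta(t)+\gamma(t)=\ell(x,t+2)-\ell(x,t)$ takes both positive and negative values, by Lemma \ref{growth}. Hence exactly one of the following holds:
\begin{align*}
&\ell(J,t\pm1)\ge\ell(x,t)\ \mbox{ for all }t,&&\mbox{and we call $J$ {\it heavy} at $x$};\\
&\ell(J,t\pm1)\le\ell(x,t)\ \mbox{ for all }t,&&\mbox{and we call $J$ {\it light} at $x$}.
\end{align*}
We record three properties.

\vskip5pt

(i) \ {\it Two disjoint subfamilies cannot both be heavy at $x$.} Indeed, the complement of a heavy family is light, and a subfamily of a light family is light.

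(ii) \ {\it A family $J$ with at least two members is heavy.} Additivity at $w\in J$ gives $\ell(w,t-1)+\ell(w,t+1)\ge\ell(x,t)$. So $\ell(J,t-1)+\ell(J,t+1)\ge2\ell(x,t)$. If $J$ were light, it would follow that $\ell(J,t\pm1)=\ell(x,t)$, and $J$ would be heavy as well.

(iii) \ {\it For adjacent vertices $x$ and $y$, the family $\{y\}$ is light at $x$ if and only if $\{x\}$ is heavy at $y$.} The two conditions are the same inequalities.

\vskip5pt

By (iii), on every edge one end is heavy at the other. So by (i) all multiplicities are $1$. By (i) and (ii), all valences are at most $3$. By Lemma \ref{limit}$(4)$ there is a vertex $o$ of valence $3$, and by (i) and (ii) each single neighbour of $o$ is light at $o$.

Now let $\{y\}$ be light at $x$. Then $\{x\}$ is heavy at $y$, so the other neighbours of $y$ form a light family. By (ii) there is at most one of them. Starting from $o$ and repeating this argument, we obtain the shape of $T$ and the inequalities (\ref{down}).

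Finally let $g\in G$. Since $o$ is the only vertex of valence $3$, the automorphism $g$ acts on the $\tau$-orbit of $o$ as a power $\tau^n$. It preserves $\ell$, so $n=0$ by Lemma \ref{growth}. As $G$ acts freely, $g=1$.
\end{proof}

\subsection{The case that $T$ is finite} By Lemma \ref{growth}, $\ell$ attains its minimum on $\Z T$, and does so at finitely many vertices. Among them choose $Y=(v,t)$ with $t$ maximal. Then $\ell(E)>\ell(Y)$ for every proper successor $E$ of $Y$.

Let $d\ge1$. By Lemma \ref{limit}$(1)$ and $(3)$, for almost all $i$ no path of length less than $d$ leads from $Y_i$ to an injective module. So Lemma \ref{deep} gives indecomposable modules $Y_i'$ with $\rad^d(Y_i,Y_i')\ne\rad^{d+1}(Y_i,Y_i')$. These define a vertex $Y'$ at the end of a path of length $d$ from $Y$; say $Y'=(w,t+d)$. By Lemma \ref{persist}$(2)$,
$$\ell(v,t-2m)\le\ell(w,t+d-2m)\qquad\mbox{for all }m\in\Z.$$
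Choose $m$ with $t+d-2m\in\{0,1\}$. As $T$ is finite, the right-hand side is then bounded independently of $d$, whereas $t-2m\le1-d$. Letting $d\to\infty$ contradicts Lemma \ref{growth}.

\subsection{The case that $T$ is infinite} Let $o=x_0,x_1,x_2,\dots$ be an infinite arm, and let $y$ and $y'$ be the other two neighbours of $o$. We may take $\varepsilon(o)=0$. By (\ref{down}), for even $t$ the sequence $\ell(x_a,t-a)$ is non-increasing in $a$. Put
$$L(t)=\lim_{a\to\infty}\ell(x_a,t-a),\qquad M(t)=\ell(o,t)-L(t).$$

{\bf Step 1.} \ The function $L$ is non-increasing, and $M$ is non-decreasing.

Additivity at the vertices $x_a$ with $a\ge1$ shows that the difference $\ell(x_a,t-a)-\ell(x_{a+1},t-a+1)$ is the same for all $a\ge0$. Comparing $a=0$ with $a\to\infty$, and using (\ref{down}), we get
\begin{equation}\label{LM}
\begin{aligned}
L(t)-L(t+2)&=\ell(o,t)-\ell(x_1,t+1)\ge0,\\
M(t+2)-M(t)&=\ell(o,t+2)-\ell(x_1,t+1)\ge0.
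\end{aligned}
\end{equation}

{\bf Step 2.} \ One has $L(s)\le\ell(y,s+1)$ for all even $s$.

By Step 1 and Lemma \ref{growth}, there is an even $t$ with $L(t)<\ell(y,t+1)$. Let $a$ be minimal with $\ell(x_a,t-a)<\ell(y,t+1)$. By (\ref{down}), $a\ge1$. The only path in $\Lambda=\Z T$ from $(x_a,t-a)$ to $(y,t+1)$ is
$$(x_a,t-a)\longrightarrow\cdots\longrightarrow(x_1,t-1)\longrightarrow(o,t)\longrightarrow(y,t+1).$$
By the minimality of $a$, the value of $\ell$ at each non-initial vertex is at least $\ell(y,t+1)$, hence greater than $\ell(x_a,t-a)$.

The path is sectional, and so are the corresponding paths in $\Gamma_A$ for almost all $i$. Composites of irreducible maps along them do not lie in $\rad^{a+2}$. So Lemma \ref{persist}$(2)$ applies with $d=a+1$, and gives
$$L(s)\le\ell(x_a,s-a)\le\ell(y,s+1)\qquad\mbox{for all even }s.$$

{\bf Step 3.} \ Additivity at $o$, Step 2 and (\ref{LM}) give
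\begin{align*}
\ell(y',s+1)&=\big(\ell(o,s)-\ell(y,s+1)\big)+\big(\ell(o,s+2)-\ell(x_1,s+1)\big)\\
&\le M(s)+\big(M(s+2)-M(s)\big)=M(s+2).
\end{align*}
Since $M$ is non-decreasing, $\ell(y',s+1)$ stays bounded as $s\to-\infty$. This contradicts Lemma \ref{growth}.

\vskip5pt

Both cases are impossible, so the assumption of Section 4 is false. Theorem \ref{finite} is proved. \hfill$\square$

\section{\bf Proof of Theorems \ref{main} and \ref{shape}, and of Corollary \ref{middle}}

\subsection{} Let $\Z\Delta$ be a stable component without $\tau$-periodic modules. Let $F$ be the set of vertices of $\Delta$ whose $\tau$-orbits meet a wild pattern. It is finite by Theorem \ref{finite}.

\begin{Lem}\label{rest} Each connected component $\Delta'$ of $\Delta\setminus F$ is of Dynkin type, of Euclidean type, or of type $A_\infty$, $A_\infty^\infty$ or $D_\infty$.
\end{Lem}

\begin{proof} Let $T$ be the universal covering tree of the underlying graph of $\Delta'$, with the valuations and the orientation pulled back. If $T$ had a hyperbolic subtree $H$, then the composite $\Z H\to\Z T\to\Z\Delta'\subseteq\Z\Delta$ would be a wild pattern meeting orbits outside $F$. So $T$ is a tree of one of the listed types.

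If $\Delta'$ is a tree, we are done. Otherwise an infinite group acts freely on $T$. Then $T=A_\infty^\infty$, and $\Delta'$ is of Euclidean type $\widetilde A_n$.
\end{proof}

\subsection{Proof of Theorem \ref{shape}} Since $\Delta$ is connected and locally finite, $\Delta\setminus F$ has finitely many components. By Lemma \ref{rest}, each of them becomes a union of at most two quivers of type $A_\infty$ after deleting finitely many vertices. \hfill$\square$

\subsection{Proof of Theorem \ref{main}} Only finitely many components of $\Gamma_A$ are non-regular. By Theorem \ref{finite}, only finitely many contain a wild pattern. Let $C$ be any other component.

If $C$ contains a $\tau$-periodic module, then it is a stable tube, by (S2) and (S3). Otherwise $C=\Z\Delta$ with $F=\emptyset$. By Lemma \ref{rest}, it remains to exclude that $\Delta$ is Dynkin or Euclidean.

In these cases $\dim$ is additive on $\Z\Delta$, so its values on consecutive copies of $\Delta$ are related by a Coxeter transformation $\Phi$. In the Dynkin case $\Phi$ has finite order. In the Euclidean case $(\Phi^h-1)^2=0$ for some $h\ge1$. So in both cases $\dim\tau^{hn}Y$ is an affine function of $n\in\Z$, for each $Y\in C$. Being positive, it is constant. Hence the dimensions in $C$ are bounded, which contradicts (S3). \hfill$\square$

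\subsection{Proof of Corollary \ref{middle}} $(1)$ \ Discard the orbits which are non-stable or adjacent to a non-stable module; by Lemma \ref{far} there are finitely many. For each remaining module $X$, the number $\alpha(X)$ can be read off in its stable component.

A stable component which is not a whole component of $\Gamma_A$ contains a discarded orbit. So all but finitely many stable components are components of $\Gamma_A$ of the forms in Theorem \ref{main}, and for these the assertion is clear. Each of the remaining stable components has only finitely many orbits with three or more middle terms, by (S2) and Theorem \ref{shape}.

$(2)$ \ Let $\hat A$ be the repetitive algebra. Happel's embedding of $K^b(A\mbox{-}{\rm proj})$ into the stable module category of $\hat A$ is a fully faithful triangle functor ([H]). Since $A$ is Gorenstein, it preserves Auslander-Reiten triangles ([HKR, Corollary 5.3]).

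The push-down functor $\Psi$ from $\hat A$-modules to modules over the trivial extension $A\ltimes DA$ preserves indecomposability and almost split sequences. For indecomposable modules, $\Psi Y\cong\Psi Y'$ if and only if $Y'\cong\nu^nY$ for some $n$, where $\nu$ is the Nakayama shift ([G]). In the stable category, $\nu Y\cong\tau Y[2]$.

So objects with four or more middle terms give modules with $\alpha\ge4$, and two such objects give the same $\tau$-orbit only if they agree up to shift and $\tau$. Now apply $(1)$ to $A\ltimes DA$. \hfill$\square$

\section{\bf Examples}

\begin{Ex}\rm Each form in Theorem \ref{main} can occur infinitely often. The Kronecker algebra has infinitely many stable tubes. A wild hereditary algebra has infinitely many components $\Z A_\infty$ ([R1]). The group algebra of a semidihedral $2$-group in characteristic $2$ has infinitely many components of each of the forms $\Z A_\infty^\infty$ and $\Z D_\infty$ ([E1]). The last example also shows that ``four'' cannot be replaced by ``three'' in the statement that only finitely many $\tau$-orbits have four or more middle terms.
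\end{Ex}

\begin{Ex}\rm Let $Q$ be the star with five arms of length one, in any orientation.

$(1)$ \ By [R3], the path algebra $kQ$ has a regular tilting module, and the connecting component of the tilted algebra is a regular component $\Z Q$. So the exceptional components in Theorem \ref{main} can be regular.

$(2)$ \ The category $K^b(kQ\mbox{-}{\rm proj})$ has infinitely many components $\Z Q$, which are permuted by the shift ([H]). So ``up to shift'' is needed in Corollary \ref{middle}$(2)$. The stable module category of the repetitive algebra of $kQ$ is equivalent to this category. Hence Theorem \ref{main} does not extend from finite-dimensional algebras to locally bounded categories.
\end{Ex}

\begin{thebibliography}{EHSST}

\bibitem[AR]{AR} M. Auslander, I. Reiten, Representation theory of Artin algebras IV, Comm. Algebra 5(1977), 443-518.

\bibitem[ARS]{ARS} M. Auslander, I. Reiten, S. O. Smal\o, Representation theory of Artin algebras, Cambridge Stud. Adv. Math. 36, Cambridge University Press, 1995.

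\bibitem[Br]{Br} S. Brenner, On the kernel of an irreducible map, Linear Algebra Appl. 365(2003), 91-97.

\bibitem[CT]{CT} W. Chang, Q. Tang, Infinitely many components in Auslander-Reiten quivers of representation-infinite algebras over perfect fields, arXiv:2607.24466.

\bibitem[CB1]{CB1} W. Crawley-Boevey, On tame algebras and bocses, Proc. London Math. Soc. 56(1988), 451-483.

\bibitem[CB2]{CB2} W. Crawley-Boevey, Modules of finite length over their endomorphism rings, in: London Math. Soc. Lecture Note Ser. 168, 1992, 127-184.

\bibitem[CR]{CR} W. Crawley-Boevey, C. M. Ringel, Algebras whose Auslander-Reiten quivers have large regular components, J. Algebra 153(1992), 494-516.

\bibitem[E1]{E1} K. Erdmann, Blocks of tame representation type and related algebras, Lecture Notes in Math. 1428, Springer, 1990.

\bibitem[E2]{E2} K. Erdmann, On Auslander-Reiten components for group algebras, J. Pure Appl. Algebra 104(1995), 149-160.

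\bibitem[EHSST]{EHSST} K. Erdmann, M. Holloway, N. Snashall, \O. Solberg, R. Taillefer, Support varieties for selfinjective algebras, K-Theory 33(2004), 67-87.

\bibitem[G]{G} P. Gabriel, The universal cover of a representation-finite algebra, in: Lecture Notes in Math. 903, Springer, 1981, 68-105.

\bibitem[GZ]{GZ} P. Guo, P. Zhang, Exceptional cycles for perfect complexes over gentle algebras, arXiv preprint, 2019.

\bibitem[H]{H} D. Happel, Triangulated categories in the representation theory of finite dimensional algebras, London Math. Soc. Lecture Note Ser. 119, 1988.

\bibitem[HKR]{HKR} D. Happel, B. Keller, I. Reiten, Bounded derived categories and repetitive algebras, J. Algebra 319(2008), 1611-1635.

\bibitem[HPR]{HPR} D. Happel, U. Preiser, C. M. Ringel, Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules, in: Lecture Notes in Math. 832, Springer, 1980, 280-294.

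\bibitem[IT]{IT} K. Igusa, G. Todorov, A characterization of finite Auslander-Reiten quivers, J. Algebra 89(1984), 148-177.

\bibitem[Ka]{Ka} V. G. Kac, Infinite-dimensional Lie algebras, 3rd ed., Cambridge University Press, 1990.

\bibitem[K1]{K1} H. Krause, The kernel of an irreducible map, Proc. Amer. Math. Soc. 121(1994), 57-66.

\bibitem[K2]{K2} H. Krause, Generic modules over Artin algebras, Proc. London Math. Soc. 76(1998), 276-306.

\bibitem[L]{L} S. Liu, Shapes of connected components of the Auslander-Reiten quivers of Artin algebras, in: CMS Conf. Proc. 19, Amer. Math. Soc., 1996, 109-137.

\bibitem[Rm]{Rm} C. Riedtmann, Algebren, Darstellungsk\"ocher, \"Uberlagerungen und zur\"uck, Comment. Math. Helv. 55(1980), 199-224.

\bibitem[R1]{R1} C. M. Ringel, Finite dimensional hereditary algebras of wild representation type, Math. Z. 161(1978), 235-255.

\bibitem[R2]{R2} C. M. Ringel, Representation theory of finite-dimensional algebras, in: London Math. Soc. Lecture Note Ser. 116, 1986, 7-79.

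\bibitem[R3]{R3} C. M. Ringel, The regular components of the Auslander-Reiten quiver of a tilted algebra, Chinese Ann. Math. Ser. B 9(1988), 1-18.

\bibitem[S]{S} A. Skowro\'nski, Generalized standard Auslander-Reiten components, J. Math. Soc. Japan 46(1994), 517-543.

\bibitem[W]{W} P. Webb, The Auslander-Reiten quiver of a finite group, Math. Z. 179(1982), 97-121.

\bibitem[Z]{Z} Y. Zhang, The structure of stable components, Canad. J. Math. 43(1991), 652-672.

\end{thebibliography}
\end{document}
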